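\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\db}{\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
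\newtheorem{rmk}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}

\begin{document}
\title{The Dolbeault Theorem on Singular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Dolbeault theorem for arbitrary complex algebraic varieties. For every $p$, the complex of Du Bois $p$-forms is the $\db$-complex of an explicit class of forms on the regular locus, whose definition involves no resolution of singularities. On a proper variety, Deligne's Hodge filtration becomes the filtration by type on a functorial algebra of differential forms. We also show that on any normal complex space, a smooth $\db$-closed $(p,q)$-form with $q\ge1$ has local primitives that are H\"older continuous of every exponent less than one.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The ground field is $\C$, and sheaves are taken in the classical topology. A singular variety $X$ carries more than one reasonable sheaf of $(p,q)$-forms. The customary one, $E^{p,q}_X$, consists of restrictions of smooth forms from an ambient manifold. In general it satisfies neither the Poincar\'e lemma nor the Dolbeault lemma. We will use two larger sheaves. The first, $\cE^{p,q}_X$, consists roughly of the forms that become smooth after pulling back along a proper surjection. The second can be described right away. Call a form \emph{elementary} if it equals
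\begin{equation}\label{eq:elem}
u\,\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_p}{a_p}\wedge
\frac{d\bar b_1}{\bar b_1}\wedge\dots\wedge\frac{d\bar b_q}{\bar b_q},
\end{equation}
where the $a_i,b_j$ are regular functions, and $u$ is a H\"older continuous function on $X$ that vanishes wherever one of them does. Any positive H\"older exponent is allowed. Let $\cC_X^{p,q}$ be the sheaf of forms on $X_\reg$, defined almost everywhere, which are finite sums of elementary forms near each point of $X$. Set
$$\cA^{p,q}_X=\{\alpha\in\cC^{p,q}_X \mid \db\alpha\in\cC_X^{p,q+1}\},$$
where $\db\alpha$ is computed as a distribution on a dense Zariski open set. There are inclusions of fine sheaves
$$E_X^{p,q}\to\cE_X^{p,q}\to\cA_X^{p,q}.$$
The main theorem identifies the resulting Dolbeault complex with the Du Bois complex $\DB_X^p$.

\begin{thm}\label{A}
For every variety $X$ and every $p$, there is a natural isomorphism
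$$\DB^p_X\cong\big[\cA^{p,0}_X\xrightarrow{\db}\cA^{p,1}_X\xrightarrow{\db}\cA^{p,2}_X\to\cdots\big]$$
in the derived category of $\cO_X$-modules.
\end{thm}

Arapura and Hiatt \cite{AH} compare $\cH^0(\DB_X^p)$ with other sheaves of holomorphic forms. They also identify the two outer graded pieces of the Hodge filtration with those of a resolution $f:\tilde X\to X$, in a range governed by the vanishing of $R^if_*\cO_{\tilde X}$. They leave open the nature of $\cH^q(\DB^p_X)$ for $p,q>0$. Theorem \ref{A} expresses all of these sheaves through differential forms, with no hypothesis on the singularities: they are the local obstructions to solving $\db u=\alpha$.

The sheaves $\cE^{p,q}_X$ are stable under $\partial$ and conjugation as well, and they recover the whole filtered complex.

\begin{thm}\label{B}
The bigraded differential algebra $(\cE_X^{\bullet,\bullet},\partial,\db)$ is functorial for all morphisms of varieties. Its total complex resolves $\C_X$. With the filtration by type, it is isomorphic to $(\DB_X^\bullet,F)$ in the filtered derived category.
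\end{thm}

\begin{cor}
If $X$ is proper, then for all $p$ and $q$,
$$Gr_F^pH^{p+q}(X,\C)\cong H^q\big(\cE^{p,\bullet}(X),\db\big)\cong H^q\big(\cA^{p,\bullet}(X),\db\big).$$
The $\partial\db$-lemma holds in $\cE^{\bullet,\bullet}(X)$ if and only if each $H^i(X)$ is pure of weight $i$.
\end{cor}

Earlier descriptions of the Hodge filtration by smooth forms use collections of forms, of different degrees, on the members of a chosen hyperresolution \cite{De,DB,GNPP,AG}. Navarro Aznar \cite{Na} showed how to make such models commutative. The work closest to ours is that of Huber and J\"order \cite{HJ}. They identify $\cH^0(\DB^p_X)$ with the sheafification of $\Omega^p$ in the h-topology, and $\DB_X^p$ with its h-cohomology. Our $\cE_X$ is the $C^\infty$ counterpart of their sheaf. The new point is that its sections extend from every closed subvariety (Theorem \ref{ext}), which makes hypercovers unnecessary.

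We will see that $\cC_X$ consists of the forms that acquire H\"older coefficients on a finite cover. It is natural to ask whether the cover can be avoided when the given form is smooth in the customary sense. It can, and the solution is then almost Lipschitz.

\begin{thm}\label{C}
Let $X$ be a normal complex space, or more generally a reduced and locally irreducible one. Let $\varphi\in E^{p,q}_X$ be $\db$-closed, with $q\geq1$. Near each point of $X$, we have $\varphi=\db u$ on $X_\reg$, where $u$ is smooth on $X_\reg$ and is the restriction of an ambient form whose coefficients are H\"older continuous of every exponent $\theta<1$.
\end{thm}

Solvability on $X_\reg$ is due to Henkin and Polyakov \cite{HP} for complete intersections, and to Andersson and Samuelsson \cite{AS} in general; see \cite{SK} for $p>0$. The general estimate in \cite{AS} allows the solution to blow up polynomially along the singular locus. H\"older estimates, for rougher data, have been obtained on special classes of spaces, such as curves, simple surface singularities and cones \cite{FG,AZ,Ru}. As far as we know, even boundedness is new in the generality of Theorem \ref{C}.

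Two limitations should be stated. We do not describe the weight filtration by forms. Also, the proofs use resolution of singularities, and the degeneration of the Hodge spectral sequence is taken from Deligne's theory.

\section{Forms and proper covers}

A variety is a reduced separated scheme of finite type, possibly reducible. Preimages and fibre products get the reduced structure. A function is \emph{H\"older} if it is locally H\"older continuous, with some positive exponent, for the distance induced by a local embedding in a manifold.

\subsection*{Smooth and H\"older h-forms}

For $U\subseteq X$ open, let $\cG_X^{p,q}(U)$ be the space of all families $\alpha=(\alpha_V)$. Here $V$ runs over the irreducible closed subvarieties of $X$, and $\alpha_V$ is a measurable $(p,q)$-form on $V_\reg\cap U$, modulo null sets. No compatibility is imposed. A morphism $f:Y\to X$ acts by
$$(f^*\alpha)_W=(f|_W)^*\alpha_{\overline{f(W)}}.$$
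By generic smoothness, this is well defined and functorial, and $f^*$ is injective when $f$ is surjective. We say that $\alpha$ is \emph{smooth}, or \emph{H\"older}, if it is locally obtained by restricting to each $V$ a single ambient form with smooth, or H\"older, coefficients. The smooth families make up $E_X^{p,q}$. Both properties are preserved by pullback.

Suppose that, locally on $U$, each $\alpha_V$ is continuous with continuous distributional $\db\alpha_V$ on a dense Zariski open subset of $V$. We then say that $\db\alpha=(\db\alpha_V)$ is defined. Generic smoothness shows that this operation commutes with pullback. It also shows that $\db\alpha$ is defined as soon as $\db f^*\alpha$ is, for a proper surjection $f$. The same applies to $\partial$.

\begin{defn}\label{def}
The sheaf $\cE_X^{p,q}$ (resp.\ $\cC^{p,q}_X$) consists of the sections $\alpha$ of $\cG^{p,q}_X$ with the following property: each point has a neighbourhood $U$, and there is a proper surjection $f:Y\to X$, such that $f^*\alpha$ is smooth (resp.\ H\"older) on $f^{-1}U$. The sheaf $\cA_X^{p,q}$ consists of the $\alpha\in\cC_X^{p,q}$ for which $\db\alpha$ is defined and lies in $\cC_X^{p,q+1}$.
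\end{defn}

In Section \ref{sec:finite} we check that this agrees with the description in the introduction. By Nagata's theorem, a proper surjection onto a Zariski open subset extends to one onto $X$, so the definition is local. We can always take $Y$ to be smooth. Note that $\cE_X\subseteq\cA_X$, and that $\cE_X$ is stable under $\partial$, $\db$ and conjugation.

\begin{lemma}\label{formal}
Let $\cF$ be one of $\cE,\cC,\cA$.
\begin{enumerate}
\item $\cF_X$ is a fine sheaf of algebras, preserved by pullback. If $f:Y\to X$ is a proper surjection, then $\alpha\in\cG_X$ lies in $\cF_X$ if and only if $f^*\alpha$ lies in $\cF_Y$.
\item Let $\pi:Y\to X$ be proper and an isomorphism over the complement of a closed subvariety $Z$, and let $D=\pi^{-1}Z$. Sections of $\pi_*\cF_Y$ and $\cF_Z$ that agree on $D$ come from a unique section of $\cF_X$.
\item Let $f:Y\to X$ be finite and surjective. If a finite group $G$ acts on $Y$ over $X$, transitively on fibres, then $\cF_X=(f_*\cF_Y)^G$.
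\item A section of $\cC_X$ is determined by the form it defines almost everywhere on $X_\reg$. If $\alpha,\beta\in\cC_X$ and these forms satisfy $\db\alpha=\beta$ on a dense Zariski open set, then $\alpha\in\cA_X$ and $\db\alpha=\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by taking fibre products of covers. Finitely many suffice over a neighbourhood of a point, because the fibres of $f$ are compact.

For (2), define $\alpha_V$ by the section on $Z$ if $V\subseteq Z$, and by the section on the strict transform of $V$ otherwise. Then apply (1) to $Y\sqcup Z\to X$.

For (3), the map $f^{-1}V\to V$ is generically a covering on whose fibres $G$ is transitive. So an invariant family descends, and (1) applies.

For (4), work locally and choose a smooth $Y$ on which $\alpha$ and $\beta$ are H\"older. Discard the components of $Y$ that do not dominate a component of $X$. The map $f$ remains surjective, and the first claim follows by continuity on $Y$. The equation $\db f^*\alpha=f^*\beta$ holds outside a nowhere dense analytic subset. It therefore holds everywhere, since both forms are locally bounded. By mollification, it restricts to every complex submanifold of $Y$. Now use (1).
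\end{proof}

\subsection*{An extension theorem}

\begin{thm}\label{ext}
Let $Z\subseteq X$ be a closed subvariety, and let $\cF$ be one of $\cE,\cC,\cA$. The restriction $\cF_X\to\cF_Z$ is surjective.
\end{thm}

The idea is that a finite cover of $X$ retracts holomorphically onto $Z$, at least generically.

\begin{proof}
We may assume that $X$ is affine. As the sheaves are fine, it is equivalent to extend a global section $\alpha\in\cF(Z)$. We use induction on $k=\dim Z$, starting from $Z=\emptyset$.

Let $Z_1$ be a $k$-dimensional component of $Z$. Choose a morphism $\nu:X\to\A^k$ that is finite on $Z_1$. Let $\hat Z$ be the normalization of $\A^k$ in a Galois closure of $\C(Z_1)$. Write $G$ for the Galois group, $s:\hat Z\to Z_1$ for the natural map, and $e$ for its degree. Put $Y=X\times_{\A^k}\hat Z$, with the maps
$$f:Y\to X,\quad f(x,t)=x,\qquad\qquad r:Y\to Z_1,\quad r(x,t)=s(t).$$
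Then $f$ is finite and surjective, and $G$ is transitive on its fibres. The graph $\Delta=\{(s(t),t)\}$ is an irreducible component of $f^{-1}Z$, and $r=f$ on it. Let $\Delta'$ be the union of the other components.

Make this construction for each $k$-dimensional component. Choose a closed subvariety $Z'\subset Z$ of dimension less than $k$ that contains the singular locus and the smaller components of $Z$. We also require it to contain, for each $Z_1$, the set $r(\Delta\cap\Delta')$ and the points of $Z_1$ over the branch locus of $\hat Z\to\A^k$. By induction $\alpha|_{Z'}$ extends to $X$. After subtracting an extension, we may assume that $\alpha|_{Z'}=0$.

Let $g_i$ and $g'_j$ generate the ideals of $\Delta$ and $\Delta'$ in $Y$. The function
$$\chi=\frac{\sum|g_j'|^2}{\sum|g_i|^2+\sum|g_j'|^2}$$
is smooth on the blow up $b:Y'\to Y$ of the ideal $(g_i,g_j')$. The form $\chi\, b^*r^*\alpha$ vanishes over $\Delta\cap\Delta'$. By Lemma \ref{formal}(2), it comes from some $\gamma\in\cF(Y)$ with
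$$\gamma|_\Delta=(f^*\alpha)|_\Delta,\qquad\gamma|_{\Delta'}=0.$$
By Lemma \ref{formal}(3), there is $\alpha_1\in\cF(X)$ with $f^*\alpha_1=\frac1e\sum_{\sigma\in G}\sigma^*\gamma$. For an irreducible $W\subseteq f^{-1}Z$, we get
$$(f^*\alpha_1)_W=\frac{m_W}{e}(f^*\alpha)_W,\qquad m_W=\#\{\sigma\in G\mid\sigma W\subseteq\Delta\}.$$
This is zero if $f(W)\subseteq Z'$ or $f(W)\not\subseteq Z_1$. Otherwise let $(z,t)$ be a general point of $W$. Then $m_W$ counts the $\sigma$ with $s(\sigma t)=z$, and this number is $e$ because $z\notin Z'$. Every irreducible subvariety of $Z$ not contained in $Z'$ lies in exactly one component. So the sum of the forms $\alpha_1$, over all $k$-dimensional components, extends $\alpha$.
\end{proof}

\begin{cor}\label{MV}
In the situation of Lemma \ref{formal}(2), the following sequence is exact:
$$0\to\cF_X\to\pi_*\cF_Y\oplus\cF_Z\to\pi_*\cF_D\to0 .$$
\end{cor}

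\begin{proof}
The map $\cF_Y\to\cF_D$ is surjective with fine kernel, so it stays surjective under $\pi_*$.
\end{proof}

We also need a normal form. Let $Y$ be smooth and $D\subset Y$ a simple normal crossing divisor, given near a point by $z_1\cdots z_k=0$ in algebraic local coordinates. The \emph{Kummer covers} at this point are given by $z_i=w_i^N$ for $i\le k$ and $z_i=w_i$ for $i>k$. As analytic germs over $Y$, they do not depend on the coordinates. A section of $\cE_Y$ (resp.\ $\cC_Y$) is \emph{tame along $D$} if, near each point, it becomes smooth (resp.\ H\"older) on some Kummer cover.

\begin{lemma}\label{tame}
Let $X$ be affine, and take finitely many compactly supported sections of $\cE_X$ or $\cC_X$. There are a nonzerodivisor $g\in\cO(X)$ and an ideal $J$ with $V(J)\subseteq Z=V(g)$, with the following property. Suppose that $\pi:Y\to X$ is a morphism from a smooth variety, $J\cO_Y$ is invertible, and $D=\pi^{-1}Z$ is a simple normal crossing divisor. Then the pullbacks of the sections are tame along $D$. We may also arrange that $X\setminus Z$ is smooth.
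\end{lemma}

\begin{proof}
Choose a proper surjection $T\to X$ on which all the sections are smooth, resp.\ H\"older. Passing to a closed subvariety of $T$, we may assume that $T$ is the closure of a finite \'etale cover of a smooth dense open set $X\setminus V(g)$. By flattening \cite[5.2.2]{RG}, the strict transform of $T$ is finite over the blow up of an ideal $J$ as above. By base change we get a finite surjection $T_Y\to Y$, \'etale outside $D$, with a map $T_Y\to T$ over $X$.

The local fundamental group of $Y\setminus D$ is $\mathbb Z^k$. So, for suitable $N$, the pullback of $T_Y$ to the Kummer cover has a local holomorphic section $\sigma$ outside $D$. By finiteness and Riemann's theorem, $\sigma$ extends across $D$. Pulling back the forms on $T$ along $\sigma$ gives smooth, resp.\ H\"older, forms. These induce the required families, because over a general point of any subvariety, $\sigma$ simply selects a sheet of a covering.
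\end{proof}

\section{The Hodge filtration}

Let $\varepsilon:X_\bullet\to X$ be a cubical hyperresolution \cite[Exp.~I]{GNPP}. The analytic Du Bois complex $(\DB_X^\bullet,F)$ is represented by $\Tot\varepsilon_*E^{\bullet,\bullet}_{X_\bullet}$, filtered by the first degree. In particular, $\DB^p_X=\Tot\varepsilon_*E_{X_\bullet}^{p,\bullet}$. When $X$ is proper, the spectral sequence of $F$ degenerates at $E_1$ and induces the Hodge filtration \cite{De,DB}. Throughout this section, $\cF$ is $\cE$ or $\cA$.

\begin{thm}\label{main}
For every variety $X$ and every $p$, the maps
$$\cF_X^{p,\bullet}\longrightarrow\Tot\varepsilon_*\cF^{p,\bullet}_{X_\bullet}\longleftarrow\Tot\varepsilon_*E^{p,\bullet}_{X_\bullet}=\DB_X^p$$
are quasi-isomorphisms.
\end{thm}

Even on a smooth variety, $\cF_X$ is much larger than $E_X$. We treat this case first.

\begin{prop}\label{smooth}
If $X$ is smooth, then $E_X^{p,\bullet}\to\cF_X^{p,\bullet}$ is a quasi-isomorphism.
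\end{prop}

\begin{proof}
Let $Q_X=\cF^{p,\bullet}_X/E_X^{p,\bullet}$, a bounded complex of fine sheaves. We show that it is acyclic by induction on $\dim X$. The case of a point is clear.

Let $\pi:Y\to X$ be the blow up of a smooth nowhere dense centre $Z$, with exceptional divisor $D$. We have the usual exact triangle \cite{DB}
$$\Omega_X^p\to\mathbf R\pi_*\Omega_Y^p\oplus\Omega_Z^p\to\mathbf R\pi_*\Omega_D^p\xrightarrow{+1}.$$
Compare it with Corollary \ref{MV}. Since $Q_Z$ and $Q_D$ are acyclic by induction, $Q_X\to\pi_*Q_Y$ is a quasi-isomorphism. The same then holds for any composition $\pi$ of such blow ups.

Now assume that $X$ is affine. Represent a class in $\cH^q(Q_X)_x$ by the germ of a compactly supported $\alpha\in\cF^{p,q}(X)$. By Lemma \ref{tame} and Hironaka's principalization theorem, there is a composition $\pi:Y\to X$ of smooth blow ups such that $\pi^*\alpha$ and $\db\pi^*\alpha$ are tame along a divisor $D$. Let $\cT\subseteq\cF_Y^{p,\bullet}$ be the subcomplex of forms $\beta$ for which $\beta$ and $\db\beta$ are tame along $D$. It consists of fine sheaves and contains $E_Y^{p,\bullet}$.

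By Lemma \ref{formal}(3), a stalk of $\cT$ is the union over $N$ of the $\mu_N^k$-invariant germs on the Kummer covers. These germs are smooth if $\cF=\cE$, and H\"older with H\"older $\db$ if $\cF=\cA$. The classical Dolbeault lemma holds in both classes, and we can average over $\mu_N^k$. Moreover, the invariant holomorphic $p$-forms on a Kummer cover are the pullbacks of holomorphic $p$-forms on $Y$. Hence $\cT$ resolves $\Omega_Y^p$, and $\pi_*(\cT/E_Y^{p,\bullet})$ is acyclic. The class of $\pi^*\alpha$ in $\cH^q(\pi_*Q_Y)_x$ comes from this complex, so it vanishes. Therefore the class of $\alpha$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{B}]
The right hand map is a quasi-isomorphism by the proposition. A cubical hyperresolution is built in finitely many steps \cite[Exp.~I, \S2]{GNPP}. Each step replaces varieties $X'$ of a diagram by the other three vertices $Y,Z,D$ of squares over $X'$ as in Lemma \ref{formal}(2). By Corollary \ref{MV}, each step changes the total complex by a quasi-isomorphism. So the left hand map is one as well.

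For $\cF=\cE$, both maps commute with $\partial$. They therefore give filtered quasi-isomorphisms between $(\cE^\bullet_X,F)$ and $(\DB_X^\bullet,F)$, compatible with the maps from $\C_X$. Since $\DB_X^\bullet\simeq\C_X$, Theorem \ref{B} follows. All of these isomorphisms are natural in $X$, because a morphism of varieties admits a hyperresolution as a diagram.
\end{proof}

\begin{cor}\label{hodge}
Let $X$ be proper, let $Z\subseteq X$ be a closed subvariety, possibly empty, and let $\cF(X,Z)$ be the kernel of $\cF(X)\to\cF(Z)$. Then $H^i_c(X\setminus Z,\C)=H^i(\cE^\bullet(X,Z))$, the Hodge filtration is induced by the filtration by type, and
$$Gr_F^pH_c^{p+q}(X\setminus Z,\C)\cong H^q\big(\cF^{p,\bullet}(X,Z),\db\big).$$
\end{cor}

\begin{proof}
By Theorem \ref{ext}, this kernel is quasi-isomorphic to the shifted cone of $\cF(X)\to\cF(Z)$, in each degree $p$. That cone computes the Hodge filtration on $H^i(X,Z)$ and its graded pieces \cite{De,DB}.
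\end{proof}

\begin{cor}
Let $X$ be proper.
\begin{enumerate}
\item A class in $H^{p+q}(X,\C)$ lies in $F^p\cap\bar F^q$ if and only if it is represented by a closed form in $\cE^{p,q}(X)$.
\item $\cE^{\bullet,\bullet}(X)$ satisfies the $\partial\db$-lemma if and only if $H^i(X)$ is pure of weight $i$ for all $i$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), one direction is clear. For the other, take representatives $\alpha\in F^p$ and $\beta\in\bar F^q$, and write $\alpha-\beta=d\gamma$. As $\gamma$ has degree $p+q-1$, it is a sum $\gamma'+\gamma''$ with $\gamma'\in F^p$ and $\gamma''\in\bar F^q$. Then $\alpha-d\gamma'=\beta+d\gamma''$ has type $(p,q)$.

For (2), both spectral sequences of the double complex degenerate at $E_1$. By \cite[5.17]{DGMS}, the $\partial\db$-lemma is then equivalent to $F$ and $\bar F$ being $i$-opposed on each $H^i$. This holds if $H^i$ is pure. Conversely, it gives
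$$i\dim H^i=2\sum_p p\dim Gr_F^pH^i=\sum_w w\dim Gr^W_wH^i .$$
All weights $w$ are at most $i$, so $H^i$ is pure.
\end{proof}

\section{H\"older forms and finite covers}\label{sec:finite}

We now remove the proper covers from Definition \ref{def}. Given an elementary form \eqref{eq:elem}, put $h=\prod a_i\prod b_j$. We regard the form as a section of $\cG_X$ by using the formula on the subvarieties not contained in $V(h)$, and zero on the others.

\begin{thm}\label{finite}
Let $X$ be affine. For a germ $\alpha$ of $\cG_X^{p,q}$, the following are equivalent:
\begin{enumerate}
\item $\alpha\in\cC_X^{p,q}$;
\item $\alpha$ becomes H\"older on a finite cover obtained by adjoining roots of regular functions;
\item $\alpha$ is a finite sum of elementary forms.
\end{enumerate}
\end{thm}

\begin{lemma}\label{holder}
Let $u$ be a function on an open subset of an affine variety $X$.
\begin{enumerate}
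\item If $f:Y\to X$ is projective and surjective and $u\circ f$ is H\"older, then so is $u$.
\item If $u$ is H\"older, $m$ is Lipschitz and $|u|\le C|m|^2$, then $u/m$, extended by zero, is H\"older.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), work over a compact set. By \L ojasiewicz's inequality, a pair $(y,y')$ lies within distance $C|f(y)-f(y')|^\theta$ of $Y\times_XY$, for some $\theta>0$. The H\"older function $u(f(y))-u(f(y'))$ vanishes on $Y\times_XY$, and the claim follows.

For (2), let $\theta\le1$ be an exponent for $u$, and take two points at a small distance $\delta$. If $|m|\le2\delta^{\theta/2}$ at both, then $u/m=O(\delta^{\theta/2})$ at both. Otherwise $|m|\ge\delta^{\theta/2}$ at both, and its two values are comparable. The values of $u/m$ then differ by $O(\delta^{\theta}/\delta^{\theta/2})+O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
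Clearly (2) implies (1). To see that (3) implies (2), put $a_i=s_i^N$ and $b_j=t_j^N$. Then \eqref{eq:elem} becomes
$$N^{p+q}\,\frac um\,ds_1\wedge\dots\wedge ds_p\wedge d\bar t_1\wedge\dots\wedge d\bar t_q,\qquad m=\prod s_i\prod\bar t_j .$$
\L ojasiewicz's inequality gives $|u|\le C|h|^\theta$ for some $\theta>0$, so $|u|\le C|m|^2$ for large $N$. By the lemma $u/m$ is H\"older, and H\"older functions extend to the ambient space.

We prove that (1) implies (3) for compactly supported $\alpha\in\cC(X)$, by induction on $\dim X$. All functions $u$ will have compact support. The case $\dim X=0$ is trivial. Let $g$, $Z$ and $J$ be as in Lemma \ref{tame}.

By induction, $\alpha|_Z$ is a sum of elementary forms on $Z$. For each of them, lift the $a_i$ and $b_j$ to $X$, and extend $u$ to a H\"older function $u_1$ on $X$. Set
$$\tilde u=u_1\cdot\kappa\Big(\frac{|h|^2}{|h|^2+|g|^2}\Big),$$
where $\kappa$ is smooth, vanishes near $0$, and has $\kappa(1)=1$. On $V(g,h)$, where $u_1$ vanishes, set $\tilde u=0$. Choose a resolution $\pi:Y\to X$ such that $D=\pi^{-1}Z$ has simple normal crossings, and $J$ and all the ideals $(g,h)$ become invertible. We can take $\pi$ to be the blow up of an ideal $I$ with $V(I)\subseteq Z$.

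The function $\tilde u$ is H\"older on $Y$, hence on $X$ by Lemma \ref{holder}. It vanishes on $V(h)$ and restricts to $u$ on $Z$. Replacing each $u$ by $\tilde u$, we obtain a sum $\beta$ of elementary forms on $X$ with $\beta|_Z=\alpha|_Z$. At a point in the support of $\pi^*\tilde u$, the function $h$ divides $g$. There each $a_i$ and $b_j$ is a unit times a monomial in the local equations of $D$. The computation in the first paragraph now shows that $\pi^*\beta$ is tame along $D$. Replacing $\alpha$ by $\alpha-\beta$, we may assume that $\alpha|_Z=0$ and that $\pi^*\alpha$ is tame along $D$.

Each $y\in Y$ lies in a chart $\operatorname{Spec}\cO(X)[I/c]$ with $c\in I$, and $c$ has no zeros in this chart outside $D$. Choose local coordinates $z_1,\dots,z_n$ at $y$ of the form $z_i=c_i/c^{\,l}$ with $c_i\in\cO(X)$. We arrange that $D=\{z_1\cdots z_k=0\}$ near $y$, and that $z_i(y)\neq0$ for $i>k$. On a Kummer cover,
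$$\pi^*\alpha=\sum v_{KL}\,dw_K\wedge d\bar w_L$$
with H\"older coefficients. This form restricts to zero on $\{w_i=0\}$ for $i\le k$. So $v_{KL}$ vanishes on that hyperplane unless $i\in K\cup L$. It follows that
$$\pi^*\alpha=\sum u_{KL}\,\frac{dz_K}{z_K}\wedge\frac{d\bar z_L}{\bar z_L},$$
where $u_{KL}$, a constant multiple of $v_{KL}w_K\bar w_L$, is invariant and vanishes on $D$.

Multiply by the members of a smooth partition of unity on $Y$, subordinate to small neighbourhoods of such points $y$. The resulting coefficients vanish on $D$, so they descend to $X$, where they are H\"older by Lemma \ref{holder}. They vanish wherever $c$ or some $c_i$ does. Substituting $dz_i/z_i=dc_i/c_i-l\,dc/c$ expresses $\alpha$ as a finite sum of elementary forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{finite} and Lemma \ref{formal}(4), the sheaves $\cC_X$ and $\cA_X$ of Definition \ref{def} are those of the introduction. Apply Theorem \ref{main}.
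\end{proof}

\begin{rmk}
Growth conditions on $X$ itself, without finite covers, appear in Barlet's sheaf $\alpha_X^p$ \cite{Ba} and in Valette's de Rham theorem for bounded forms \cite{V2}. Example \ref{ex1} shows that the covers are needed here.
\end{rmk}

\section{On the Dolbeault--Grothendieck lemma}

This section is analytic, and is independent of the previous ones. Let $\Omega\subset\C^N$ be a ball, and let $X\subsetneq\Omega$ be a closed analytic subset that is irreducible at each of its points. Theorem \ref{C} is contained in the following statement.

\begin{thm}\label{DG}
Let $\varphi$ be a smooth $(p,q)$-form on $\Omega$, with $q\ge1$, whose restriction to $X_\reg$ is $\db$-closed. On any ball $\Omega'\Subset\Omega$ there is a $(p,q-1)$-form $u$, with coefficients in $C^\theta$ for all $\theta<1$, whose restriction to $X_\reg$ is smooth and satisfies $\db u=\varphi$.
\end{thm}

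We will correct $\varphi$, without changing its restriction to $X_\reg$, to a bounded cocycle on the ambient ball. Fix balls $\Omega'\Subset\Omega_1\Subset\Omega_2\Subset\Omega$. Let $X_0=X\cap\overline\Omega_2$, which we may assume is nonempty, and let $T(r)$ be its open $r$-neighbourhood.

\subsection*{A homotopy at small scales}

A \emph{flat form} is an $L^\infty$ form $\alpha$ with $d\alpha\in L^\infty$. We write $|\alpha|_*=|\alpha|+|d\alpha|$. Flat forms are dual to flat chains. They pull back functorially under Lipschitz maps, compatibly with $d$ and with products, and they obey the usual homotopy formula \cite[Ch.~IX, X]{Wh}. We say that $\alpha$ \emph{vanishes on $X$} if its pullback under every Lipschitz map from an open subset of a Euclidean space into $X$ is zero. Such forms make up a differential ideal.

We use two theorems of Valette. Here ``definable'' means globally subanalytic.
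\begin{enumerate}
\item[(V1)] For $x\in X$ and small $\epsilon$, there is a definable Lipschitz homotopy $r_t:B(x,\epsilon)\to B(x,\epsilon)$, with $r_1=\mathrm{id}$ and $r_0\equiv x$, that fixes $x$ and preserves $X$ \cite[Thm.~3.4.1, Rem.~3.4.2]{V3}.
\item[(V2)] Given finitely many definable families of subsets of $\R^m$, the parameter space has a finite definable partition, over each piece of which the families are simultaneously trivialized by a definable family of bi-Lipschitz homeomorphisms of $\R^m$ \cite{V1}, \cite[Ch.~3]{V3}.
\end{enumerate}

\begin{lemma}\label{contract}
There is $c_0\geq1$ with the following property. For all small $\rho$ and all $y\in X_0$, there is a $\rho^{-c_0}$-Lipschitz homotopy $h_t:B(y,\rho^{c_0})\to B(y,\rho)$ that preserves $X$, where $h_1$ is the inclusion and $h_0$ is constant with value in $X$.
\end{lemma}

\begin{proof}
Let $X_1$ be a compact definable neighbourhood of $X_0$ in $X$. Apply (V2) to the families $X_1-x$ and $\{0\}$, for $x\in X_0$. On each piece of the partition, transport one homotopy from (V1). Lipschitz constants vary definably in a definable family. So there is a definable function $\Lambda\ge1$ on $X_0$, and for each $x$ a $\Lambda(x)$-Lipschitz homotopy $B(x,1/\Lambda(x))\to\Omega$ from the constant $x$ to the inclusion, which fixes $x$ and preserves $X$.

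Choose closed definable sets $\emptyset=Z_{-1}\subset Z_0\subset\dots\subset Z_m=X_0$ such that $\Lambda$ is continuous on each $Z_k\setminus Z_{k-1}$. By \L ojasiewicz's inequality, $\Lambda(x)\le C\dist(x,Z_{k-1})^{-l}$ on this set, where the distance to $\emptyset$ is $1$. Put $s_{-1}=\rho$ and $s_k=s_{k-1}^{l+2}$. Take the least $k$ for which some $x\in Z_k$ has $|x-y|\le s_k$. Then $\dist(x,Z_{k-1})\ge s_{k-1}/2$, so $\Lambda(x)\le C's_{k-1}^{-l}$ and $\Lambda(x)s_k\le C'\rho^2$. Thus the homotopy at $x$ is defined on $B(y,s_k)$ and maps it into $B(y,\rho)$. We can take $c_0=(l+2)^{m+1}$.
\end{proof}

\begin{lemma}\label{homotopy}
There is $c\ge1$ with the following property. For small $\rho$, there is a linear operator $S_\rho$ of degree $-1$, from flat forms on $T(\rho)$ vanishing on $X$ to flat forms on $T(\rho^c)$ vanishing on $X$, such that $dS_\rho+S_\rho d$ is the restriction map, and for almost all $w$,
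$$|S_\rho\alpha|_*(w)\le\rho^{-c}\esssup_{B(w,\rho)\cap T(\rho)}|\alpha|_* .$$
\end{lemma}

\begin{proof}
We follow Weil's proof of the de Rham theorem (cf.\ \cite[\S9]{BT}), keeping track of bounds. Put $r_0=\rho/2$, $r_{k+1}=r_k^{c_0}/2$ and $\eta=r_{2N+1}/6$. Let $\{y_a\}$ be a maximal $\eta$-separated subset of $X_0$. Choose smooth $\chi_a\geq0$, supported in $B(y_a,3\eta)$, with $\sum\chi_a=1$ on $T(\eta)$ and $|d\chi_a|\le C/\eta$. Their supports have bounded overlap.

Consider \v Cech cochains indexed by the tuples $(a_0,\dots,a_k)$ whose points are pairwise within $6\eta$. The value at such a tuple is a flat form, vanishing on $X$, on a ball centred at $y_{a_0}$. Let $\delta$ be the \v Cech differential, and let $d'=(-1)^kd$ on $k$-cochains. Lemma \ref{contract} gives an operator $K_k$, from $k$-cochains on balls of radius $r_k$ to $k$-cochains on balls of radius $r_k^{c_0}$, such that $d'K_k+K_kd'$ is restriction. This includes form degree $0$, since our functions vanish on $X$. Because $r_{k+1}+6\eta\le r_k^{c_0}$, the composite $K_{k+1}\delta K_k$ is defined.

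Let $\iota\alpha$ be the $0$-cochain of restrictions of $\alpha$. Put $S^0=K_0\iota$ and $S^k=-K_k\delta S^{k-1}$. Induction on $k$ gives
$$d'S^0+S^0d=\iota,\qquad d'S^k+S^kd=-\delta S^{k-1}.$$
Also $S^{2N}=0$ for reasons of degree. On $T(\eta)$, the formula
$$P\beta=\sum\chi_{a_0}\,d\chi_{a_1}\wedge\dots\wedge d\chi_{a_k}\wedge\beta_{a_0\dots a_k}$$
satisfies $dP=P(d'+\delta)$ and $P\iota=1$. So $S_\rho=P\sum_kS^k$ is a homotopy. It is built from a bounded number of operators whose norms are bounded by powers of $1/\rho$. Its value near $w$ involves only balls contained in $B(w,\rho)$. This gives the estimate.
\end{proof}

\subsection*{Bounded cocycles}

Let $I^j\subseteq\Omega^j_{\C^N}$ be the coherent sheaf on $\Omega$ of holomorphic $j$-forms that restrict to zero on $X_\reg$. Let $M^j\subseteq E^{0,j}_\Omega$ be the submodule generated over the smooth functions by their conjugates. Then $\db M^j\subseteq M^{j+1}$. Pulling back to a resolution shows that the sections of $I^j$ restrict to zero on every stratum of an analytic stratification of $X$. A Lipschitz map into $X$ is tangent to the strata almost everywhere. Hence the sections of $M^j$ vanish on $X$ in the above sense.

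After shrinking $\Omega$ slightly, choose a finite resolution $(F_\bullet,a)$ of $\Omega^p_{\C^N}/I^p$ by trivial holomorphic bundles, with $F_0=\Omega^p_{\C^N}$. We view $\varphi$ as an $F_0$-valued $(0,q)$-form. With the usual sign rule, $\nabla=\db+a$ acts on $F_\bullet$-valued $(0,*)$-forms, and $\nabla^2=0$.

\begin{lemma}\label{lift}
There are smooth $F_k$-valued $(0,q+k)$-forms $\varphi_k$, with $\varphi_0=\varphi$, such that $\psi=\nabla\sum\varphi_k$ is a section of $F_\bullet\otimes M^\bullet$.
\end{lemma}

\begin{proof}
We use two theorems of Malgrange \cite[Ch.~VI, \S1]{Ma}. Smooth functions are flat over real analytic functions. A smooth section lies in a submodule generated by real analytic sections if its Taylor series at every point lies in the corresponding formal submodule.

We first claim that $\db\varphi\in I^p\otimes E^{0,q+1}_\Omega+F_0\otimes M^{q+1}$. It suffices to check this formally at a point $x\in X$. Let $\pi:Y\to X$ be a resolution, and let $y\in\pi^{-1}(x)$. The ring $\hat\cO_{X,x}$ is a domain, since $X$ is irreducible at $x$. It injects into $\hat\cO_{Y,y}$, because $\pi$ has full generic rank. The $\cO_X$-module $\Omega^j_{\C^N}/I^j$ is torsion free and $\pi$ is generically a local isomorphism. So the completion of this module injects into $\hat\Omega^j_{Y,y}$. Now the Taylor series of $\db\varphi$ lies in the completed tensor product over $\C$ of formal $p$-forms in $z$ and formal $(q+1)$-forms in $\bar z$, and its pullback to $Y$ is zero. Completed tensor products of linearly compact vector spaces are exact, and the claim follows.

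Next, $E^{0,j}_\Omega/M^j$ is flat over $\cO_\Omega$. Indeed, its real analytic analogue is the pullback of a coherent sheaf from the second factor of the complexification, and so is flat over the first factor. Therefore $F_\bullet\otimes(E^{0,j}_\Omega/M^j)$ is exact in positive degrees. The same holds for global sections, as the sheaves are fine. The claim gives $\varphi_1$ with $\db\varphi_0+a\varphi_1\equiv0$ modulo $M^\bullet$. Then $a\db\varphi_1\equiv0$, so exactness gives $\varphi_2$ with $\db\varphi_1+a\varphi_2\equiv0$, and so on.
\end{proof}

Call a bounded $(0,*)$-form \emph{null on $X$} if the restrictions to $X_\reg$ of its standard mollifications tend to zero as currents. This property is preserved by uniform limits and by multiplication by smooth functions. It holds for forms that are $O(\dist(\cdot,X))$. It also holds for the $(0,*)$-part of a flat form vanishing on $X$. Indeed, the product of the current $[X_\reg]$ with a test form on $X_\reg$ is a flat chain, and its mollifications converge to it in the flat norm.

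\begin{prop}\label{bounded}
On $\Omega_1$ there is a bounded $F_\bullet$-valued form $v$, null on $X$, with $\nabla v=\psi$.
\end{prop}

\begin{proof}
\emph{Step 1: passing from $\db$ to $d$.} Fix a large integer $n$. Taking holomorphic derivatives of coefficients, set
$$\Psi(w;z)=\sum_{|\mu|\le n}\frac{\partial^\mu\psi}{\partial w^\mu}(w)\,\frac{(z-w)^\mu}{\mu!}.$$
Let $V$ be the span of the polynomial sections of $F_\bullet$ of degree at most $n$ and of their images under $a$. It is a finite dimensional complex of holomorphic sections. We regard $\Psi$ as a $V$-valued form in $w$. Holomorphic derivatives preserve $M^\bullet$, so $\Psi$ vanishes on $X$.

On $V$-valued flat forms $\Theta$, put $\mathbf d=d_w+a$. The operators $S_\rho$ act in $w$ alone, so they are also homotopies for $\mathbf d$. Let $\ev\Theta$ be the $(0,*)$-part of $\Theta(z;z)$. Since the elements of $V$ are holomorphic,
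$$\nabla\ev\Theta=\ev\mathbf d\Theta,\qquad\ev\Psi=\psi .$$
Let $\|\Theta\|_s$ be the essential supremum of $|\Theta(\,\cdot\,;z)|_*(w)$, over $w$ in the domain of $\Theta$ and $|z-w|\le s$. Lemma \ref{homotopy}, applied for each fixed $z$, gives
\begin{equation}\label{eq:est}
\|S_\rho\Theta\|_s\le C\rho^{-c}\|\Theta\|_{s+\rho},\qquad|\ev\Theta|\le C\|\Theta\|_0 .
\end{equation}

Let $R=\mathbf d\Psi$. The sum defining $\partial_w\Psi$ telescopes to $O(|z-w|^n)$. Since $\db\psi=-a\psi$, Leibniz's rule gives $\db_w\Psi+a(z)\Psi=O(|z-w|^{n+1})$. Finally $d_wR=-aR$. Hence $\|R\|_s\le Cs^n$.

\emph{Step 2: solving to high order along $X$.} Let $\rho_j=2^{-j}\rho_0$ with $\rho_0$ small, and put $\sigma_j=\rho_{j+1}^c$ and $\tau_j=\sigma_j^c$. Set $B_0=\Psi$, and $B_j=S_{\rho_j}R$ for $j\ge1$. Then $\mathbf dB_j=R$ for every $j$. So $B_j-B_{j+1}$ is $\mathbf d$-closed on $T(\sigma_j)$, and on $T(\tau_j)$ it equals $\mathbf d\Gamma_j$, where $\Gamma_j=S_{\sigma_j}(B_j-B_{j+1})$. By \eqref{eq:est},
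$$\|B_j\|_{\rho_j}\le C\rho_j^{\,n-c},\qquad\|\Gamma_j\|_0\le C\rho_j^{\,n-c-c^2},$$
with $C$ independent of $j$. Choose cutoff functions $\kappa_j$, supported in $T(\tau_j)$ and equal to $1$ on $T(\tau_j/2)$, with $|d\kappa_j|\le C/\tau_j$. Set $v'=\sum_{j\geq0}\kappa_j\ev\Gamma_j$. Then
$$\nabla v'=\sum_{j\ge0}\big(\kappa_j\ev(B_j-B_{j+1})+\db\kappa_j\wedge\ev\Gamma_j\big).$$
In both series the $j$th term is $O(\rho_j^{\,n'})$, where $n'=n-c-2c^2$. So they converge uniformly, and $v'$ is bounded and null on $X$.

Suppose that $t=\dist(z,X_0)$ is small and positive, and let $l$ be the least index with $\tau_l/2\le t$. At $z$, the terms of $\nabla v'$ with $j<l$ add up to $\psi-\ev B_l$. Hence the bounded $\nabla$-closed form $g=\psi-\nabla v'$ satisfies
$$|g|\le C\rho_l^{\,n'}\le C't^{\,n'/c^2}.$$

\emph{Step 3: removing the error.} Outside $X$ the complex $F_\bullet$ is exact. As in \cite{AW}, it has the smooth contraction $b=a^*(aa^*+a^*a)^{-1}$. By \L ojasiewicz's inequality, $b$ and $\db b$ are $O(t^{-m})$ on $\Omega_1$, with $m$ independent of $n$. The operator $\nabla b+b\nabla=1+\db b$ is unipotent and commutes with $\nabla$. So $v''=b(1+\db b)^{-1}g$ satisfies $\nabla v''=g$ outside $X$. If $n$ is large, then $v''=O(t)$. In particular $v''$ is null on $X$, and the equation $\nabla v''=g$ holds across $X$. Take $v=v'+v''$.
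\end{proof}

\begin{proof}[Proof of Theorem \ref{DG}]
The form $\Phi=\sum\varphi_k-v$ is bounded and $\nabla$-closed on $\Omega_1$. Its component $\Phi_k$ is an $F_k$-valued $(0,q+k)$-form. By descending induction on $k$, let $U_k$ be the solution of minimal $L^2$ norm of
$$\db U_k=\Phi_k-aU_{k+1}.$$
The right side is $\db$-closed, square integrable, locally bounded and of positive degree. So $U_k$ exists by H\"ormander's theorem. By interior elliptic regularity it lies in $W^{1,s}_{\mathrm{loc}}$ for all $s<\infty$, and hence in $C^\theta_{\mathrm{loc}}$ for all $\theta<1$.

Put $u=U_0$, so that $\db u=\varphi-v_0-aU_1$. Mollify this equation, restrict it to $X_\reg$, and pass to the limit. The term $v_0$ disappears because it is null on $X$. The term $aU_1$ disappears because $U_1$ is continuous and $aF_1=I^p$. Thus $\db u=\varphi$ on $X_\reg$.

It remains to make $u$ smooth on $X_\reg$. This is automatic if $q=1$. Otherwise take a cutoff function $\kappa$ in a chart of $X_\reg$, and a second one $\kappa'$ equal to $1$ near the support of $\kappa$. Let $s$ be the Bochner--Martinelli transform of $\kappa'u$. Then $s$ lies in $C^{1+\theta}$ for all $\theta<1$, and is smooth wherever $u$ is. By Koppelman's formula, $u-\db s$ is smooth near the support of $\kappa$. Replace $u$ by $u-\db(\kappa(s-s'))$, where $s'$ is a smooth approximation of $s$. The new solution is smooth wherever $u$ was, and also on the interior of $\{\kappa=1\}$. Repeat this over a locally finite cover of $X_\reg\cap\Omega_1$. The $j$th correction has compact support in $X_\reg$, and we can choose it to have an ambient extension of $C^{1-1/(j+1)}$ norm at most $2^{-j}$. The corrections then converge in every $C^\theta$.
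\end{proof}

\section{Criterion for Du Bois singularities}

We return to algebraic varieties. By definition, $X$ is Du Bois if $\cO_X\to\DB_X^0$ is a quasi-isomorphism. It is pre-$k$-Du Bois \cite{SVV} if $\cH^q(\DB_X^p)=0$ for $p\le k$ and $q>0$. Theorem \ref{A} turns both conditions into statements about the $\db$-equation.

\begin{thm}
A variety $X$ is Du Bois if and only if the following two conditions hold:
\begin{enumerate}
\item[(D1)] Every germ of a H\"older function on $X$ that is holomorphic on $X_\reg$ is holomorphic.
\item[(D2)] For $q\ge1$, every $\db$-closed germ in $\cA_X^{0,q}$ is $\db$ of a germ in $\cA_X^{0,q-1}$.
\end{enumerate}
It is pre-$k$-Du Bois if and only if the analogue of \textup{(D2)} holds in $\cA^{p,\bullet}_X$ for all $p\le k$.
\end{thm}

\begin{proof}
Under the isomorphism of Theorem \ref{main}, the map $\cO_X\to\DB_X^0$ is the inclusion $\cO_X\to\cA_X^{0,\bullet}$. The sheaf $\cC_X^{0,0}$ consists of the H\"older functions. So (D1) and (D2) say that this inclusion is a quasi-isomorphism. The last statement is immediate from Theorem \ref{A}.
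\end{proof}

\begin{rmk}
Rational singularities are Du Bois \cite{Ko}, so on such varieties $\cA^{0,\bullet}_X$ is a fine resolution of $\cO_X$ by an algebra of forms. More generally, let $X$ be normal, with $R^if_*\cO_{\tilde X}=0$ for $1\le i\le k$. Then $\cH^q(\DB^0_X)=0$ for $1\le q\le k$ by \cite{AH}, so (D2) holds in these degrees.
\end{rmk}

We close with three examples that mark the limits of Theorems \ref{A} and \ref{C}.

\begin{ex}\label{ex1}
The finite covers in Theorem \ref{finite} are necessary, even for rational singularities. Let $X=\{xy=z^2\}$, with $(x,y,z)=(s^2,t^2,st)$. The form
$$s\,dt-t\,ds=\frac z2\Big(\frac{dy}y-\frac{dx}x\Big)$$
is a $\db$-closed section of $\cA_X^{1,0}$. It has the same weight under scaling as $dx$, $dy$ and $dz$. If it were a combination of these with continuous coefficients, rescaling would make the coefficients constant. But it is not in the span of $s\,ds$, $t\,dt$ and $s\,dt+t\,ds$.
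\end{ex}

\begin{ex}
Theorem \ref{C} fails for Lipschitz data. Let $X\subset\C^3$ be the cone over a smooth plane quintic $C$, and let $\pi:\tilde X\to X$ be the blow up of the vertex. A Dolbeault representative of a nonzero class in $H^1(C,\cO_C(2))$ gives a $\db$-closed $(0,1)$-form $\varphi$ on $X\setminus\{0\}$. Its ambient coefficients can be chosen smooth away from $0$ and positively homogeneous of degree one, hence Lipschitz. The form $\pi^*\varphi$ is smooth, and its class in $R^1\pi_*\cO_{\tilde X}$ is nonzero. So $\db u=\varphi$ has no bounded solution near the vertex.
\end{ex}

\begin{ex}
The solution in Theorem \ref{C} cannot be taken in $E_X$. On the irreducible plane curve germ $(z,w)=(t^3,t^7+t^8)$, the form $\bar w\,d\bar z$ has no smooth primitive \cite[\S1]{AS}.
\end{ex}

\end{document}
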